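# The Minimax Constant of Multivariate Convex Regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact first-order asymptotics of the minimax risk of convex regression with random design, in every dimension. The difficulty of estimating a given convex function is an integral of a power of its Hessian determinant, and one estimator attains this bound at all functions simultaneously. Under a constraint on the gradient, least favourable priors have a limit shape, which is an optimal transport potential. The universal factor in these formulas is bounded above and below independently of the dimension.

## Introduction

In *convex regression* one observes
$$Y_i=f(X_i)+\sigma\xi_i,\qquad 1\le i\le n,$$
where $f$ is an unknown convex function on a convex body $\Omega\subset\mathbb R^d$, the $X_i$ are independent random points of $\Omega$, and the $\xi_i$ are independent standard Gaussian variables. The *minimax risk* of a class of functions is the smallest mean squared prediction error that an estimator can guarantee over the class.

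We determine this risk up to a factor $1+o(1)$. For a uniform design, and for functions whose gradient lies in a convex body $K$, it is asymptotic to
$$c_d\,\bigl(|\Omega|\,|K|\bigr)^{\frac2{d+4}}\Bigl(\frac{\sigma^2}{n}\Bigr)^{\frac4{d+4}}.$$
The number $c_d$ is the value of a Bayesian problem about convex perturbations of a paraboloid. We have no closed form for it, but we prove that it lies between two absolute constants.

Exact minimax constants originate with Pinsker's theorem on ellipsoids [19]. Donoho and Johnstone [5] treated Besov bodies, where the constant is also defined by a Bayesian problem. Both results use coordinates in which asymptotically least favourable priors are products, and the convexity constraint offers no such coordinates.

For convex regression the rate $n^{-4/(d+4)}$ is known: see Han and Wellner [13] and Kur, Gao, Guntuboyina and Sen [16]. The latter also show that least squares misses this rate when $d\ge5$. Kur and Putterman [17] reach it in polynomial time, up to logarithmic factors. Local lower bounds in dimension one are due to Guntuboyina and Sen [11], and the rate for estimating a convex body from its support function to Gardner, Kiderlen and Milanfar [8] and Guntuboyina [10]. These results leave open whether the normalised minimax risk converges, and what the best possible risk near a given function is.

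Our argument is local, like those of Zador [24] for quantisation and Gruber [9] for approximation by polytopes. Near almost every point a convex function is close to a quadratic, and we graft independent random convex functions onto such neighbourhoods. The seams of the grafts could reveal information about their interiors. We control this with the identity of Guo, Shamai and Verdú [12] between information and Bayes risk.

A second difficulty is that equivalence with white noise is available for smoothness above $d/2$ [20], which does not cover convex functions in high dimension. We compare mutual informations instead, by replacing the observations one at a time. This use of Lindeberg's method is familiar in other inference problems [14, 15].

After the description of the model (Section 1), we reduce the problem to white noise (Section 2) and study the neighbourhood of a paraboloid (Section 3). Section 4 contains the local minimax theorem, from which Section 5 deduces the global constant and the limit shape. Section 6 bounds $c_d$, and Section 7 treats convex bodies.

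## 1. Description of the model

Let $d\ge1$ and let $\Omega\subset\mathbb R^d$ be a convex body. The design points have density $q$, and
$$Y_i=f(X_i)+\sigma(X_i)\xi_i.$$
The functions $q$ and $\sigma$ are known, continuous and positive on $\Omega$. Put $p=q/\sigma^2$ and $\|g\|^2=\int g^2p$. The minimax risk of a class $\mathcal F$ is
$$R_n(\mathcal F)=\inf_{\hat f}\sup_{f\in\mathcal F}\mathbb E_f\|\hat f-f\|^2 .$$
For constant $\sigma$, the usual prediction risk is $\sigma^2R_n$. Throughout,
$$\alpha=\frac4{d+4},\qquad \lambda=\frac{1-\alpha}2,\qquad Q(x)=\frac{|x|^2}2,$$
and $B$ is the closed unit ball.

Let $\mathcal C_b$ be the set of convex functions on the interior of $\Omega$ that are bounded by $b$ in absolute value. If $\Omega$ is not a polytope, we also require them to be $b$-Lipschitz. This set is compact in $L^2$, and convergence in it implies uniform convergence on compact subsets of the interior. Except in Section 6, the constants $C$ may depend on $d,\Omega,q,\sigma,b$.

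**Fact 1.** *For every $\varepsilon>0$, the set $\mathcal C_b$ has an $\varepsilon$-net in $L^4(\Omega)$ with at most $\exp(C\varepsilon^{-d/2})$ elements.*

For Lipschitz functions this is Bronshtein's theorem [2], which holds even in the uniform norm; see [22, Corollary 2.7.10]. For bounded functions on polytopes it is due to Gao and Wellner [7].

**Fact 2** (Alexandrov's theorem; see [18]). *A convex function $f$ has a second-order Taylor expansion at almost every point. For every Borel set $D$ of such points, $\int_D\det\nabla^2f\le|\nabla f(D)|$.*

The risk will be governed by the functional
$$J(f)=\int_\Omega p^{\frac d{d+4}}\,(\det\nabla^2f)^{\frac2{d+4}}\,dx .$$

## 2. Information and Bayes risk

Unless otherwise stated, random functions take finitely many values. Let $F$ be such a function and let $S\subset\Omega$. The *white noise observation of precision $t$ on $S$* is $\sqrt t\,F+\xi$, where $\xi$ is standard Gaussian noise on $L^2(S,p\,dx)$. We write $I_t(F;S)$ for its mutual information with $F$, and $w_t(F;S)$ for the Bayes risk in $L^2(S,p\,dx)$.

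We omit $S$ when $S=\Omega$, and add a superscript $\circ$ when $p$ is replaced by $1$. The supremum of $w_t$ over random elements of a class $\mathcal G$ is denoted by $W_t(\mathcal G)$.

The function $t\mapsto w_t$ is nonincreasing. It is subadditive over partitions of $S$, and additive if the restrictions of $F$ to the parts are independent. The identity $\frac{d}{dt}I_t=\frac12w_t$ of [12] gives, for $0\le t<t'$,
$$\tfrac12(t'-t)\,w_{t'}\le I_{t'}-I_t\le\tfrac12(t'-t)\,w_t .\tag{1}$$

**Lemma 1.** *If $F\in\mathcal C_b$, then*
$$I_t(F;S)\le C|S|^{\lambda}t^{1-\alpha},\qquad w_t(F;S)\le C|S|^{\lambda}t^{-\alpha}.$$

*Proof.* We follow Yang and Barron [23]. Let $T$ be a nearest point to $F$ in the net of Fact 1. Conditioning on $T$, and then using (1) and Hölder's inequality, gives
$$I_t(F;S)\le C\varepsilon^{-d/2}+\frac t2\,\mathbb E\int_S(F-T)^2p\le C\varepsilon^{-d/2}+Ct|S|^{1/2}\varepsilon^2 .$$
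Optimise over $\varepsilon$. The second bound follows from $w_t\le2I_t/t$. ∎

Let $I_n^{\rm reg}(F)$ and $r_n(F)$ be the mutual information and the Bayes risk for $n$ regression observations. Put $\zeta=d/(d+8)$, and note that $\zeta<1-\alpha$.

**Proposition 1.** *For $F\in\mathcal C_b$ and $n\ge1$,*
$$|I_n^{\rm reg}-I_n|\le Cn^{\zeta},\qquad \bigl|I_{n+1}^{\rm reg}-I_n^{\rm reg}-\tfrac12r_n\bigr|\le Cn^{\zeta-1}.$$

*Proof.* Let $\mathcal A=\mathcal A_{k,l}$ be the $\sigma$-field generated by $k$ regression observations and $l$ white noise observations of precision one, all with independent noises. The latter amount to one observation of precision $l$. Set
$$v(x)=\operatorname{Var}(F(x)\mid\mathcal A),\qquad e_{k,l}=\inf_g\,\mathbb E\int(F-g)^4dx,$$
where $g$ runs over the $\mathcal A$-measurable estimators. The number $e_{k,l}$ is nonincreasing in each index. Since $v(x)\le\mathbb E[(F-g)^2(x)\mid\mathcal A]$ for every such $g$, we have $\mathbb E\int v^2\le e_{k,l}$.

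Apply Lemma 5(a) of the Appendix conditionally on $\mathcal A$, and also on the new design point in the regression case. It shows that one more observation, *of either kind*, increases the information by
$$\tfrac12\,\mathbb E\int vp+O(e_{k,l}).\tag{2}$$

We now bound $e_{k,l}$. Take $T$ as in Lemma 1, and put $G=\mathbb E[F\mid\mathcal A,T]$ and $\bar F=\mathbb E[F\mid\mathcal A]$. Since
$$F-G=(F-T)-\mathbb E[F-T\mid\mathcal A,T],$$
we have $\mathbb E\int(F-G)^4\le16\varepsilon^4$. By boundedness and Lemma 5(b),
$$\mathbb E\int(G-\bar F)^4\le C\,\mathbb E\|G-\bar F\|^2\le C\,I(T;\text{next observation}\mid\mathcal A),$$
again for either kind of observation.

Along $n$ successive observations of one kind, these conditional informations add up to at most the entropy of $T$. Hence
$$n\max(e_{n,0},e_{0,n})\le Cn\varepsilon^4+C\varepsilon^{-d/2}.$$
Taking $\varepsilon=n^{-2/(d+8)}$ and using monotonicity, we get $e_{k,l}\le C(1+k+l)^{\zeta-1}$.

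The second assertion is now (2) with $l=0$. By (2) again, the informations at $(k+1,l)$ and $(k,l+1)$ differ by $O(e_{k,l})$. Summing over $k+l=n-1$ gives the first assertion. ∎

**Corollary 1.** *Fix $\varepsilon\in(0,1)$ and an integer $M$. Uniformly over $F\in\mathcal C_b$ and over functions $T$ of $F$ with at most $M$ values,*
$$w_{(1+\varepsilon)n}(F)-o(n^{-\alpha})\le r_n(F)\le\mathbb E\,w_{(1-\varepsilon)n}(F\mid T)+o(n^{-\alpha}).$$
*Here $w_t(F\mid T)$ is the Bayes risk under the conditional law of $F$ given $T$.*

*Proof.* Let $m=\lfloor(1+\varepsilon)n\rfloor$. Proposition 1, the monotonicity of $r_n$ and (1) give
$$\tfrac12(m-n)r_n\ge I_m-I_n-O(n^\zeta)\ge\tfrac12(m-n)w_m-O(n^\zeta).$$
Next let $m=\lceil(1-\varepsilon)n\rceil$. Conditioning on $T$ lowers each $I_t$ by an amount between $0$ and $\log M$. Therefore
$$\tfrac12(n-m)r_n\le I_n-I_m+O(n^\zeta)\le\tfrac12(n-m)\,\mathbb E\,w_m(F\mid T)+\log M+O(n^\zeta).$$
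It remains to divide by $|m-n|/2$ and to use $\zeta-1<-\alpha$. ∎

## 3. Asymptotics near the paraboloid

**Definition 1.** Let $\mathcal D$ be the set of convex functions on $\mathbb R^d$ that equal $Q$ outside $[0,1]^d$. We set
$$c_d=\sup_{t>0}\ t^\alpha\,W_t^\circ(\mathcal D;[0,1]^d).$$

Convexity along a coordinate line shows that $|g-Q|\le1/8$ for $g\in\mathcal D$. Lemma 1 then gives $c_d<\infty$, and any nondegenerate prior gives $c_d>0$.

We shall often change variables. Suppose that $p$ is a constant $p_0$ and that
$$F(x_0+My)=\ell(y)+\rho^2G(y),$$
where $\ell$ is a deterministic affine function. Squared distances are multiplied by $\kappa=p_0\rho^4|\det M|$, so
$$w_t(F;x_0+MS)=\kappa\,w^\circ_{\kappa t}(G;S).\tag{3}$$
If $p_0=1$ and $M=\rho I$, then $\kappa=\rho^{d+4}$ and $\kappa^{1-\alpha}=\rho^d$. For a suitable $\ell$, this *parabolic scaling* preserves $Q$. It also preserves the quantity
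$$(\text{precision})^\alpha\times\text{risk}\,/\,\text{volume}.$$

For $0<\eta\le1$, let $\mathcal N_\eta$ be the set of convex functions on $2B$ with $|g-Q|\le\eta$. Their restrictions to $B$ are uniformly bounded and uniformly Lipschitz. Thus
$$\gamma(\eta)=\limsup_{t\to\infty}\ t^\alpha\,W_t^\circ(\mathcal N_\eta;B)/|B|$$
is finite.

**Lemma 2.** *Let $c<c_d$ and $0<\eta\le1$. For every large $t$ there is a random $G\in\mathcal N_\eta$ with $w_t^\circ(G;B)\ge c|B|t^{-\alpha}$.*

*Proof.* Choose $t_0$ and a random $Q+\varphi\in\mathcal D$ with $t_0^\alpha w_{t_0}^\circ>c$. Put $h=(t_0/t)^{1/(d+4)}$ and
$$G(x)=Q(x)+h^2\sum_z\varphi_z(x/h-z).$$
The $\varphi_z$ are independent copies of $\varphi$, and the sum runs over the $z\in\mathbb Z^d$ with $h(z+[0,1]^d)\subset B$.

The distributional Hessian of each summand is supported in its cube, and is at least $-I$ times Lebesgue measure on that cube. So $G$ is convex, and $|G-Q|\le h^2/8$. The cubes exhaust $B$ as $h\to0$. The result follows from (3) and additivity. ∎

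The next lemma grafts one element of $\mathcal N_\eta$ onto another.

**Lemma 3.** *Let $0<\theta<1/2$, $\eta=\theta^2/10$ and $\omega=\theta^{\lambda/2}$. For $f,g\in\mathcal N_\eta$ define*
$$P_fg=\max\{f,\ (1-\theta)g+\theta/2-3\eta\}\ \text{ on }B,\qquad P_fg=f\ \text{ outside }B.$$
*Then $P_fg$ is convex, equals $f$ near $\partial B$, and satisfies $|P_fg-f|\le\theta$. For deterministic $f$ and random $G$ in $\mathcal N_\eta$,*
$$w_t^\circ(P_fG;B)\ge w^\circ_{(1+\omega)t}(G;B)-C\omega t^{-\alpha},$$
*where $C$ depends only on $d$.*

*Proof.* Put $\tilde g=(1-\theta)g+\theta/2-3\eta$. The difference $\tilde g-f$ is within $2\eta$ of
$$\theta(1-|x|^2)/2-3\eta.$$
It is therefore negative on $\partial B$, nonnegative on $(1-\theta)B$, and at most $\theta$ everywhere. The first assertions follow, since convexity is a local property.

The functions $P_fG$ and $\tilde G$ agree on $(1-\theta)B$. For either of them, observing the remaining shell adds at most the information carried by the shell alone. The shell has volume at most $C\theta$, so Lemma 1 gives
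$$|I_u^\circ(P_fG;B)-I_u^\circ(\tilde G;B)|\le C\omega^2u^{1-\alpha}\qquad(u>0).$$
Apply (1) to both functions between $t$ and $t'=(1+\omega)t$. This yields
$$w_t^\circ(P_fG;B)\ge w_{t'}^\circ(\tilde G;B)-C\omega t^{-\alpha}.$$
Finally,
$$w_{t'}^\circ(\tilde G;B)=(1-\theta)^2w^\circ_{(1-\theta)^2t'}(G;B)\ge w_{t'}^\circ(G;B)-C\theta t^{-\alpha},$$
and $\theta\le\omega$. ∎

**Proposition 2.** $\lim_{\eta\to0}\gamma(\eta)=c_d$.

*Proof.* The function $\gamma$ is nondecreasing, and $\gamma\ge c_d$ by Lemma 2. Take $\theta,\eta,\omega$ as in Lemma 3, and let $\gamma'<\gamma(\eta)$. By that lemma, there is an unbounded set $\mathcal T$ such that, for each $t\in\mathcal T$, some random $G_t\in\mathcal N_\eta$ satisfies
$$w_t^\circ(P_QG_t;B)\ge\gamma''|B|t^{-\alpha},\qquad\gamma''=\gamma'(1+\omega)^{-\alpha}-C\omega.$$

Consider the packings of cubes by finitely many disjoint balls with radii in $\{t^{1/(d+4)}:t\in\mathcal T\}$. Let $\delta$ be the supremum of their densities. We claim that $\delta=1$. Given one packed cube, inscribe a much larger admissible ball in a new cube, and fill almost all of the complement with copies of the first cube. This gives
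$$\delta\ge2^{-d}|B|+(1-2^{-d}|B|)\,\delta,$$
which proves the claim.

Take a packing of density close to $1$ in a cube of side $R$, and shrink it to the unit cube. In each ball, replace $Q$ by an independent, parabolically scaled copy of the corresponding $P_QG_t$. The result is a random element of $\mathcal D$.

At precision $R^{d+4}$, a ball of radius $t^{1/(d+4)}/R$ has rescaled precision exactly $t$. By (3) and additivity, $c_d\ge\gamma''$. Let $\gamma'\uparrow\gamma(\eta)$, and then $\theta\to0$. ∎

## 4. Local minimax risk

For $f\in\mathcal C_b$, let $U_\delta(f)$ be the set of convex functions $g$ such that $|g-f|\le\delta$, and $g=f$ outside a compact subset of the interior of $\Omega$.

If $\nabla f$ takes its values in a convex body $K$, then so does $\nabla g$. Indeed, the derivative of $g$ along a chord of direction $u$ is nondecreasing, and agrees with that of $f$ near the end of the chord. It is therefore at most $\max_{y\in K}\langle u,y\rangle$. In particular $U_\delta(f)\subset\mathcal C_{b+\delta}$.

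**Theorem 1.**

(i) *For every $f\in\mathcal C_b$ and $\delta>0$, we have $J(f)<\infty$ and*
$$\liminf_{n\to\infty}n^\alpha R_n(U_\delta(f))\ge c_dJ(f).$$

(ii) *There are estimators $\hat f_n$, not depending on $b$, such that whenever $f_n\to f$ in some $\mathcal C_b$,*
$$\limsup_{n\to\infty}n^\alpha\,\mathbb E_{f_n}\|\hat f_n-f_n\|^2\le c_dJ(f).$$

### 4.1. Covering by ellipsoids

Write $a(x)$ for the integrand of $J(f)$. At a point $x$ where $H=\nabla^2f(x)$ is positive definite, and for $\rho>0$, put
$$\Phi(y)=x+\rho H^{-1/2}y,\qquad E=\Phi(B),\qquad g^\sharp=\rho^{-2}(g-\ell)\circ\Phi,$$
where $\ell$ is the affine function tangent to $f$ at $x$.

**Lemma 4.** *For every $\eta>0$, almost all of $\{a>0\}$ is covered by countably many disjoint ellipsoids of this form, each satisfying the following conditions:*

1. *$\rho\le1$, and $\Phi(2B)$ lies in the interior of $\Omega$;*
2. *$f^\sharp\in\mathcal N_{\eta/2}$;*
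3. *on $E$, the function $p$ is within a factor $1+\eta$ of $p(x)$;*
4. *$|E|\,a(x)$ is within a factor $1+\eta$ of $\int_Ea$.*

*Proof.* By Fact 2, $a$ is locally integrable. At almost every point of $\{a>0\}$ the four conditions hold for all small $\rho$, by the Taylor expansion, the continuity of $p$ and Lebesgue's differentiation theorem. At each point the ellipsoids have a fixed shape. We may thus apply Vitali's covering theorem, in the form that allows the eccentricity bound to depend on the point [21, Chapter IV, §3]. ∎

For such an ellipsoid put $\kappa=p(x)\rho^{d+4}(\det H)^{-1/2}$. A direct computation gives
$$\kappa^{1-\alpha}|B|=|E|\,a(x).\tag{4}$$
Increasing the weight makes the observation more informative and the loss larger. Comparing $p$ with constants in (3), we obtain
$$\frac{\kappa}{1+\eta}\,w^\circ_{(1+\eta)\kappa t}(F^\sharp;B)\le w_t(F;E)\le(1+\eta)\,\kappa\,w^\circ_{\kappa t/(1+\eta)}(F^\sharp;B).\tag{5}$$

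### 4.2. The lower bound

Fix $0<c<c_d$. Take $\theta\le\min(\delta,1)$ small, with $\eta$ and $\omega$ as in Lemma 3. Keep finitely many ellipsoids $E_j$ from Lemma 4.

For large $t$, let the $G_j$ be independent random functions given by Lemma 2 at the precisions $(1+\omega)(1+\eta)\kappa_jt$. Define $F$ by
$$F^\sharp=P_{f^\sharp}G_j\ \text{ on }E_j,\qquad F=f\ \text{ elsewhere}.$$
By Lemma 3, $F\in U_\delta(f)$. Additivity, (5), Lemma 3 and (4) give
$$t^\alpha w_t(F)\ge(c-C\omega)\sum_j\int_{E_j}a ,$$
where $C$ depends only on $d$. By Lemma 1, the left side is bounded independently of the ellipsoids kept. Hence $J(f)<\infty$.

Now take $t=(1+\varepsilon)n$. Since $R_n(U_\delta(f))\ge r_n(F)$, Corollary 1 gives
$$\liminf_n n^\alpha R_n(U_\delta(f))\ge(1+\varepsilon)^{-\alpha}(c-C\omega)\sum_j\int_{E_j}a.$$
Let the family of ellipsoids increase, and then let $\varepsilon\to0$, $\theta\to0$ and $c\uparrow c_d$. This proves (i).

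### 4.3. The upper bound and end of the proof of Theorem 1

Let $V_\delta(f)=\{g\in\mathcal C_b:\|g-f\|\le\delta\}$.

**Proposition 3.** *For $f\in\mathcal C_b$,*
$$\lim_{\delta\to0}\ \limsup_{t\to\infty}\ t^\alpha W_t(V_\delta(f))\le c_dJ(f).$$

*Proof.* Adding $\tau Q$ to every function does not change the risks, and only enlarges $b$. Since $J(f+Q)<\infty$, dominated convergence gives $J(f+\tau Q)\to J(f)$ as $\tau\downarrow0$. We may therefore suppose that $a>0$ almost everywhere.

Keep finitely many ellipsoids from Lemma 4, so that the uncovered set $S$ has volume at most $\eta$. If $\delta$ is small, local uniform convergence shows that $g^\sharp\in\mathcal N_\eta$ for every $g\in V_\delta(f)$ and each of these ellipsoids. We use subadditivity, (4) and (5) on the ellipsoids, and Lemma 1 on $S$:
$$\limsup_{t\to\infty}t^\alpha W_t(V_\delta(f))\le(1+\eta)^3\gamma(\eta)J(f)+C\eta^\lambda .$$
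Proposition 2 concludes the proof. ∎

We can now prove (ii). For an integer $j\ge2$, partition $\mathcal C_j$ into finitely many cells of diameter at most $1/j$, in such a way that each of $\mathcal C_1,\dots,\mathcal C_j$ is a union of cells. Write $[g]$ for the cell of $g$, and put
$$\psi_{j,n}(g)=W_{(1-1/j)n}([g]).$$
By Corollary 1 with $T=[F]$, there is $n_j$ such that, for all $n\ge n_j$ and all random $F\in\mathcal C_j$,
$$r_n(F)-\mathbb E\,\psi_{j,n}(F)\le n^{-\alpha}/j .\tag{6}$$

We use the following minimax theorem [6]. On a product of two convex sets, the first of which is compact, minimum and supremum can be exchanged for a function that is convex and lower semicontinuous in the first variable and affine in the second.

The second set is the set of finitely supported priors on $\mathcal C_j$. The first is the set of estimators with values in a fixed closed ball of $L^2(p\,dx)$ containing $\mathcal C_j$. It is weakly compact in the Hilbert space $L^2(\mathbb P_0;L^2(p\,dx))$, where $\mathbb P_0$ is the law of the data when $f=0$. The risk at $g$ is a convex function of the estimator. It is norm continuous on this set, because the loss is bounded and $\mathbb P_g\ll\mathbb P_0$. It is therefore weakly lower semicontinuous.

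Thus (6) yields a single estimator $\hat f_{j,n}$ with
$$\mathbb E_g\|\hat f_{j,n}-g\|^2\le\psi_{j,n}(g)+n^{-\alpha}/j\qquad\text{for all }g\in\mathcal C_j.$$
Take the $n_j$ increasing, and set $\hat f_n=\hat f_{j,n}$ for $n_j\le n<n_{j+1}$.

Suppose that $f_n\to f$ in $\mathcal C_b$, where we may take $b$ to be an integer. For each $\delta>0$, the cell of $f_n$ is eventually contained in $V_\delta(f)$. Proposition 3 now gives (ii). ∎

**Remark 1.** This construction proves the existence of $\hat f_n$. We make no claim about the cost of computing it.

## 5. Minimax risk and limit shape

Let $\mathcal F$ be a nonempty closed subset of $\mathcal C_b$. Choose $f_n\in\mathcal F$ nearly maximising the risk of $\hat f_n$, and extract convergent subsequences. Theorem 1(ii) gives
$$\limsup_n\ n^\alpha\sup_{g\in\mathcal F}\mathbb E_g\|\hat f_n-g\|^2\le c_dJ(f)\quad\text{for some }f\in\mathcal F.\tag{7}$$

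For a convex body $K$, let $\mathcal F(K)$ be the class of convex functions with $\nabla f\in K$ almost everywhere and $|\int_\Omega f|\le1$. It is a closed subset of some $\mathcal C_b$.

Let $\mu$ be the probability density on $\Omega$ proportional to $p^{d/(d+2)}$. By Brenier's theorem [1], there is a unique convex function $f_*$ with zero integral whose gradient pushes $\mu$ forward to the uniform law on $K$. It satisfies $\det\nabla^2f_*=|K|\mu$ almost everywhere [18].

**Theorem 2.** *In every dimension,*
$$\lim_{n\to\infty}n^{\frac4{d+4}}R_n(\mathcal F(K))=c_d\,|K|^{\frac2{d+4}}\Bigl(\int_\Omega p^{\frac d{d+2}}\Bigr)^{\frac{d+2}{d+4}}.$$
*The estimators $\hat f_n$ attain this limit for all $K$ simultaneously.*

*Moreover, let $F_n$ be drawn from any priors on $\mathcal F(K)$ whose Bayes risks are asymptotic to $R_n(\mathcal F(K))$. Then $F_n-|\Omega|^{-1}\int F_n$ converges to $f_*$ in probability, for the uniform norm.*

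*Proof.* For $f\in\mathcal F(K)$, Hölder's inequality and Fact 2 give
$$J(f)\le\Bigl(\int p^{\frac d{d+2}}\Bigr)^{\frac{d+2}{d+4}}\Bigl(\int\det\nabla^2f\Bigr)^{\frac2{d+4}}\le\Bigl(\int p^{\frac d{d+2}}\Bigr)^{\frac{d+2}{d+4}}|K|^{\frac2{d+4}}.$$
Equality holds exactly when $\det\nabla^2f=|K|\mu$ almost everywhere, and in particular for $f_*$. The upper bound follows from (7). The lower bound follows from Theorem 1(i), since $U_\delta(f_*)\subset\mathcal F(K)$ for small $\delta$.

If $f$ is any maximiser, Fact 2 shows that the image of $\mu$ under $\nabla f$ is at most the uniform law on $K$. Both are probability measures, so they coincide, and $f-f_*$ is constant.

Now apply (7) to the functions of $\mathcal F(K)$ at distance at least $\varepsilon$ from the maximisers. On this set, the normalised risk of $\hat f_n$ eventually stays a fixed amount below $c_dJ(f_*)$. A sequence of priors whose Bayes risks are asymptotic to the minimax risk must therefore give this set vanishing mass. This proves convergence in $L^2$, and the common Lipschitz bound makes it uniform. ∎

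For constant $q$ and $\sigma$, multiplying by $\sigma^2$ gives the formula of the Introduction.

On a polytope, no constraint on the gradient is needed.

**Corollary 2.** *If $\Omega$ is a polytope, the class $\mathcal C_b$ of all convex functions bounded by $b$ satisfies*
$$\lim_{n\to\infty}n^\alpha R_n(\mathcal C_b)=c_d\max_{f\in\mathcal C_b}J(f).$$

*Proof.* For $f\in\mathcal C_b$ we have $U_{\varepsilon b}((1-\varepsilon)f)\subset\mathcal C_b$. By Theorem 1(i) and the homogeneity of $J$, the lower limit is at least $c_d\sup J$. By (7), the upper limit is at most $c_dJ(f)$ for some $f\in\mathcal C_b$. ∎

## 6. Dependence on the dimension

**Theorem 3.** *For every $d\ge1$, we have $10^{-5}\le c_d\le2\cdot10^6$.*

We have not tried to optimise these numbers. What matters is that they do not depend on $d$.

*Proof of the lower bound.* We use the inequality $|B|\le(2\pi e/d)^{d/2}$. By the Minkowski–Hlawka theorem [3], some lattice $\Lambda$ of covolume one has no nonzero point in the open centred ball of volume one. Its nonzero vectors satisfy $|v|^2\ge d/(2\pi e)$.

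Let $V$ be the Voronoi cell of $\Lambda$ and put $s=1/(8\pi e)$. Let the $\theta_z$, $z\in\Lambda$, be independent and uniform on $\{0,s\}$, and set
$$G(x)=Q(x)+\max_{z\in\Lambda}\bigl(\theta_z-|x-z|^2/2\bigr).$$
This is a maximum of affine functions, and $G-Q$ is bounded. On a bounded set $G$ has finitely many realisations.

If $x\in z+(1-\frac1{2d})V$ and $v\in\Lambda\setminus\{0\}$, then
$$\tfrac12|x-z-v|^2-\tfrac12|x-z|^2\ge|v|^2/(4d)\ge s.$$
On this set, which has volume at least $1/2$, $G$ is thus a deterministic function plus $\theta_z$. The same computation shows that changing $\theta_z$ affects $G$ only on $z+(1+\frac1{2d})V$, which has volume at most $2$.

Reveal all the other variables $\theta_{z'}$. The two remaining hypotheses are at squared $L^2$ distance at most $2s^2<1$. At precision one, the error probability of the best test is at least $1/4$. The expected posterior variance of $\theta_z$ is therefore at least $s^2/8$, and it can only increase when the other variables are hidden. Summing over the cells gives
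$$w_1^\circ(G;RB)\ge\bigl(s^2/16-o(1)\bigr)|RB|\qquad(R\to\infty).$$
For large $R$, the function $R^{-2}G(R\,\cdot)$ belongs to $\mathcal N_\eta$. By (3), $\gamma(\eta)\ge s^2/16>10^{-5}$ for every $\eta$, and Proposition 2 applies. ∎

*Proof of the upper bound.* We use the Moreau envelope, which is the functional counterpart of the parallel bodies of Dudley [4] and Bronshtein [2]. The choice of the parameter $1/d$ keeps the distortion of volume bounded.

Let $g\in\mathcal D$, and extend $g-Q$ periodically from the unit cube. As in Lemma 2 the resulting function, still denoted by $g$, is convex. Put $L=1+1/d$ and
$$M_g(y)=\min_x\Bigl(g(x)+\frac d2|x-y|^2\Bigr),\qquad\psi_g=M_g-M_Q .$$
Then $M_Q=Q/L$, the function $\psi_g$ is $L\mathbb Z^d$-periodic, and $|\psi_g|\le1/8$. We regard $\psi_g$ as a function on the torus $\mathbb T=\mathbb R^d/L\mathbb Z^d$, whose volume is at most $e$.

The minimiser $x=x_g(y)$ is the proximal map of $g$. It induces a $1$-Lipschitz surjection from $\mathbb T$ onto $\mathbb R^d/\mathbb Z^d$. For any other $g'$,
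$$(g-g')(x_g(y))\le(\psi_g-\psi_{g'})(y).$$
The area formula gives $\int_{[0,1]^d}(g-g')_+^2\le\int_{\mathbb T}(\psi_g-\psi_{g'})_+^2$. Exchanging $g$ and $g'$ and adding, we get
$$\|g-g'\|_{L^2([0,1]^d)}\le\|\psi_g-\psi_{g'}\|_{L^2(\mathbb T)}.\tag{8}$$

The Hessian $H$ of $M_g$ satisfies $0\le H\le dI$, and its mean is $I/L$. By Parseval's identity,
$$\int_{\mathbb T}(\Delta\psi_g)^2=\int_{\mathbb T}\operatorname{tr}\bigl((H-I/L)^2\bigr)\le\int_{\mathbb T}\operatorname{tr}(H^2)\le d\int_{\mathbb T}\operatorname{tr}H\le ed^2 .$$
Index the Fourier modes by $k\in\mathbb Z^d$, and let $0<\varepsilon\le1$. The last inequality shows that the component of $\psi_g$ with $|k|^2>d/\varepsilon$ has norm at most $\varepsilon$. By a comparison of volumes, at most $(8\pi e/\varepsilon)^{d/2}$ modes satisfy $|k|^2\le d/\varepsilon$.

Take $\varepsilon=4^{-m}$ with $m\ge0$. Let block $0$ consist of the modes with $|k|^2\le d$. For $1\le i\le m$, let block $i$ consist of those with $4^{i-1}d<|k|^2\le4^id$. Block $i$ has dimension at most $(8\pi e\,4^i)^{d/2}$, and the corresponding component of $\psi_g$ has norm at most $4^{1-i}$.

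Cover the ball of this radius in block $i$ to accuracy $2^{i-m}\varepsilon$. Together these covers approximate every $\psi_g$ within $2\varepsilon$. The logarithm of the number of approximants is at most
$$\sum_{i=0}^m(8\pi e\,4^i)^{d/2}\log(12\cdot8^{m-i})\le10\,(8\pi e/\varepsilon)^{d/2}.$$
By (8), this partitions $\mathcal D$ into sets of diameter at most $4\varepsilon$. The argument of Lemma 1 then gives
$$W_t^\circ(\mathcal D;[0,1]^d)\le20\,t^{-1}(8\pi e/\varepsilon)^{d/2}+16\varepsilon^2.$$

Put $u=8\pi e\,t^{-2/(d+4)}$. If $u\le1$, choose $\varepsilon\in[u,4u)$. If $u>1$, use the trivial bound $W_t^\circ\le1\le u^2$. In both cases
$$t^\alpha W_t^\circ(\mathcal D;[0,1]^d)\le20+256(8\pi e)^2<2\cdot10^6.\qquad∎$$

## 7. The case of convex bodies

Let $A\subset\mathbb R^{d+1}$ be an unknown nonempty compact convex set, contained in the centred ball of radius $\Gamma$, and let $h_A$ be its support function. We observe $h_A(U_i)+\sigma\xi_i$, where $\sigma$ is constant and the $U_i$ are independent and uniform on the sphere $S^d$. The loss is the mean of $(h_{\hat A}-h_A)^2$ over the sphere.

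**Theorem 4.** *The minimax risk of this problem is asymptotic to*
$$c_d\,\Gamma^{\frac{2d}{d+4}}\Bigl(\frac{\sigma^2|S^d|}n\Bigr)^{\frac4{d+4}}.$$

*Proof.* The admissible support functions form a closed convex subset of $L^2(S^d)$. Projection onto it does not increase the loss, so we may allow arbitrary estimators with values in $L^2$.

Project the sphere radially onto the facets of $[-1,1]^{d+1}$. On a facet, use the coordinate $x\in[-1,1]^d$ and put $\nu=\sqrt{1+|x|^2}$. The restriction $f$ of $h_A$ to the facet is convex. It is observed in the model of Section 1, with
$$q=\frac{\nu^{-d-1}}{|S^d|},\qquad\sigma(x)=\sigma\nu,\qquad p=\frac{\nu^{-d-3}}{\sigma^2|S^d|},$$
and the loss is $\sigma^2\|\hat f-f\|^2$.

Here $\Omega$ is a disjoint union of finitely many cubes. Theorem 1 and (7) hold unchanged in this setting, because their proofs use only compactness, Fact 1 and local properties of convex functions.

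Let $k(u)$ be the product of the principal radii of curvature of $A$, which is defined for almost every $u$. By homogeneity, $\det\nabla^2f=\nu^{-d-2}k$. Since $du=\nu^{-d-1}dx$,
$$J(f)=(\sigma^2|S^d|)^{-\frac d{d+4}}\int_{S^d}k^{\frac2{d+4}}\,du .$$
The function $k$ is the density of the absolutely continuous part of the surface area measure of $A$. Hence $\int k\le\Gamma^d|S^d|$. By Jensen's inequality, $J$ is largest for the ball of radius $\Gamma$, and (7) gives the upper bound.

For the lower bound, let $f$ correspond to a ball of radius $\Gamma'<\Gamma$, and let $\delta<\Gamma-\Gamma'$. Each element of $U_\delta(f)$ agrees with $f$ near the boundaries of the facets. Its homogeneous extension is thus locally convex away from the origin, and hence convex by continuity. It is therefore the support function of an admissible set. Apply Theorem 1(i), and let $\Gamma'\uparrow\Gamma$. ∎

## 8. Appendix: The Gaussian channel

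We prove here the two elementary estimates used in Proposition 1.

**Lemma 5.** *Let $(U,T)$ take finitely many values, with $U$ in a Hilbert space and $\|U\|\le b$. Let $\xi$ be an independent standard Gaussian noise, and put $V=\mathbb E\|U-\mathbb EU\|^2$. Then*

(a) $\ \frac12V-C_bV^2\le I(U;U+\xi)\le\frac12V$;

(b) $\ I(T;U+\xi)\ge\dfrac{\mathbb E\|\mathbb E[U\mid T]-\mathbb EU\|^2}{2(1+b^2)}$.

*Proof.* We may work in the finite-dimensional span of the values of $U$.

For (a), centre $U$, so that $\|U\|\le2b$. The information equals $V/2-D$, where $D\ge0$ is the relative entropy of the law of $U+\xi$ with respect to that of $\xi$. Let $U'$ be an independent copy of $U$. Bounding $D$ by the $\chi^2$ divergence gives
$$D\le\mathbb E\,e^{\langle U,U'\rangle}-1\le C_b\,\mathbb E\langle U,U'\rangle^2\le C_bV^2,$$
because $\langle U,U'\rangle$ is bounded and has mean zero.

For (b), Hoeffding's lemma gives, for every vector $y$,
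$$\log\mathbb E\,e^{\langle y,\,U+\xi-\mathbb EU\rangle}\le\tfrac12(1+b^2)\|y\|^2.$$
By the variational formula for relative entropy, the divergence of the conditional law of $U+\xi$ given $T$ from its unconditional law is at least
$$\langle y,\mathbb E[U\mid T]-\mathbb EU\rangle-\tfrac12(1+b^2)\|y\|^2.$$
Optimise over $y$ and average over $T$. ∎
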